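\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{que}{Question}

\newcommand{\SI}{\mathcal{SI}}
\newcommand{\BI}{\mathcal{BI}}
\newcommand{\T}{\textup{T}}
\newcommand{\Sp}{\textup{Sp}}
\newcommand{\PSp}{\textup{PSp}}
\newcommand{\id}{\textup{id}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\La}{\mathcal T}

\begin{document}

\title{Arc Slides and Finite Presentability of Hyperelliptic Torelli Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\T_g$ be a closed oriented surface of genus $g$ and let $\SI_g$ be its hyperelliptic Torelli group, formed by the mapping classes that commute with a fixed hyperelliptic involution and act trivially on homology. We prove that $\SI_g$ is finitely presented for $g\ge 13$. It follows that the kernel of the Burau representation at $t=-1$ is finitely presented for braids on at least $27$ strands. The proof rests on a study of the slides of an arc in a marked sphere and of the relations among them.
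\end{abstract}

\section{Introduction}

In \cite{Me} Mess showed that the Torelli group of genus two is free of infinite rank. This group is the first nontrivial one among the hyperelliptic Torelli groups $\SI_g$. They occur in algebraic geometry, as fundamental groups of the components of the branch locus of the period map, and in braid theory, where $\SI_g\times\Z$ is the kernel of the Burau representation of $B_{2g+1}$ at $t=-1$. The problem of their finiteness properties was raised by Hain \cite{Ha} (see also \cite[Section 3]{Ma}). Brendle, Margalit and Putman \cite{BMP} found an infinite set of generators. Brendle, Childers and Margalit \cite{BCM} proved that $H_{g-1}(\SI_g)$ is not finitely generated, so that $\SI_3$ is not finitely presented, and left open whether $\SI_g$ is finitely presented in higher genus. More recently Spiridonov \cite{Sp} studied $H_2(\SI_3)$, and Gaifullin \cite{Ga} proved that the homology of the full Torelli group is finitely generated in a stable range.

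In this paper we prove that $\SI_g$ is finitely presented for every $g\ge13$. We start from an idea which Bellingeri and Cattabriga \cite{BC} used for Hilden braid groups. They single out the \emph{admissible} slides, those lying in the kernel under study, and correct an arbitrary element by slides until it fixes given arcs. We use both steps. Here a slide of an arc is admissible when its loop lifts to a null-homologous loop, and such slides generate $\SI_g$. Correcting by slides allows us to replace the stabilizer of an arc, which acts on homology through a large arithmetic group, by a bounded number of slides, which act through a virtually nilpotent group.

Several other ideas are borrowed. Admissible slides in our sense were studied by Brendle and Margalit \cite{BM}. The combination of the Bieri--Neumann--Strebel invariant with symplectic symmetry comes from \cite{EH,CEP}. Reducing a finiteness problem to a single transvection by bounded generation is the strategy of \cite{Ga} for homology.

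Section~\ref{slides} introduces slides, and Section~\ref{complexes} two complexes attached to a homology class. In Section~\ref{gen} we obtain finite sets of generators, only in the range of genera that we need. Section~\ref{rel} controls the relations among the admissible slides of one arc (Theorem~\ref{stab}). The finite presentability of $\SI_g$ and of the Burau kernels is proved in Section~\ref{pres} (Theorem~\ref{main} and Corollary~\ref{burau}).

\section{Slides of arcs}\label{slides}

Let $S$ be a sphere with $2g+2$ marked points, $g\ge3$, and let $G$ be its mapping class group. Let $\T_g\to S$ be the double cover branched over the marked points and $H=H_1(\T_g;\Z)$. An element of $G$ acts on $H$ up to sign. By the Birman--Hilden theorem \cite{FM}, the kernel $N=N(g)$ of $G\to\PSp(H)$ is isomorphic to $\SI_g$. We identify arcs, disks and homeomorphisms with their isotopy classes, and a subscript on $G$ or $N$ denotes a stabilizer.

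For orthogonal $u,v\in H$ put
$$V_u(w)=w+\langle w,u\rangle u,\qquad V_{u,v}(w)=w+\langle w,u\rangle v+\langle w,v\rangle u .$$
If $v$ and $v'$ are orthogonal to $u$, a direct computation gives
\begin{equation}\label{heis}
[V_{u,v},V_{u,v'}]=V_u^{\pm2\langle v,v'\rangle}.
\end{equation}

An \emph{arc} $a$ is embedded, joins two marked points and contains no other. Its preimage is a closed curve whose class $[a]$ is defined up to sign, and the half twist $\sigma_a$ acts as $V_{[a]}$. Two arcs have the same class modulo $2$ if and only if they have the same endpoints. We call $a$ an \emph{$x$-arc} if $[a]=\pm x$. A \emph{$k$-disk} is a disk with $k$ marked points, all interior. The preimage of a $(2k+1)$-disk $Y$ carries a unimodular sublattice $H(Y)$ of rank $2k$. The Dehn twist $T_{\partial Y}$ acts as $-1$ on $H(Y)$ and as $1$ on $H(Y)^\perp$. We say that $Y$ is \emph{orthogonal} to $x$ if $H(Y)$ is. We will use the following results.

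\begin{itemize}
\item[(A)] The elements of $N$ fix all marked points. The pure braid group of a $(2k+1)$-disk $Y$ maps onto the level two subgroup of $\Sp(H(Y))$, and so acts transitively on the primitive vectors with a given reduction modulo $2$ (Arnol'd and A'Campo; see \cite[Section 2]{BMP}).
\item[(B)] The group $N$ is generated by the elements $T_c^2$, where $c$ encloses an odd number of marked points \cite{BMP}.
\end{itemize}

Let $\rho$ be a system of $p$ disjoint $3$-disks, with $g-p\ge2$. Collapsing each disk to a marked point replaces $H$ by the orthogonal complement of the lattices of these disks. It gives a central extension
\begin{equation}\label{collapse}
1\to\Z^p\to N_\rho\to N(g-p)\to1 .
\end{equation}
Indeed, a braid on three strands that acts by $\pm1$ is a power of the boundary twist, and the signs of a lift of an element of $N(g-p)$ can be corrected by boundary twists. In particular $N_\rho$ fixes every arc contained in $\rho$.

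We attach the following objects to an arc $a$.
\begin{description}
\item[Slides] Forgetting the endpoints of $a$ gives a sphere $S'$ with $2g$ marked points. We write $G'$, $N'$ and $H'=[a]^\perp/[a]$ for its groups. The kernel $P_a$ of $G_a\to G'$ is the group of \emph{slides} of $a$. Shrink $a$ to a point $*$. The Birman exact sequence identifies $P_a/\langle\sigma_a\rangle$ with the fundamental group $F$ of the punctured sphere $S'$, based at $*$, in such a way that conjugation is the natural action on loops.
\item[Admissible slides] Let $F^+\subset F$ be the index two subgroup of loops that lift to closed loops. Let $h\colon F^+\to H'$ be the surjection given by the class of the lift at a fixed preimage of $*$. The loops in $\ker h$ are \emph{admissible}. We put $K_a=P_a\cap N$.
\item[Legs] A \emph{leg} of $a$ is an arc that meets $a$ exactly in one common endpoint.
\end{description}

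If $\Delta$ is a $3$-disk containing $a$, then $N_\Delta$ maps onto $N'$ by \eqref{collapse}. So we have an exact sequence $1\to K_a\to N_a\to N'\to1$. The first three parts of the next statement are essentially contained in \cite{BM,BMP}.

\begin{prop}\label{basic}
\begin{itemize}
\item[(i)] For a suitable sign of $[a]$, a slide along $\gamma\in F^+$ acts on $[a]^\perp$ by $v\mapsto v+2\langle v,h(\gamma)\rangle[a]$. Any other slide acts trivially on $H'$ and reverses $[a]$.
\item[(ii)] The group $K_a$ maps isomorphically onto $\ker h$. Every $V_{[a],2v}$ with $v\in[a]^\perp$ is induced by a slide of $a$.
\item[(iii)] The groups $K_a$ generate $N$.
\item[(iv)] Two legs of $a$ with the same free endpoint are related by a slide of $a$. The half twists about the legs of $a$ generate $G$.
\item[(v)] Let $b$ be an arc disjoint from a $3$-disk $\Delta$. There are arcs $y_1,y_2\subset\Delta$ and slides $t_i\in P_b\cap P_{y_i}$ such that $\sigma_b^8\in N_b\,[t_1,t_2]$.
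\end{itemize}
\end{prop}

\begin{proof}
(i) Cutting $\T_g$ along the preimage of $a$ gives the double cover of $S'$ with two holes. A slide pushes them along the two lifts of its loop. If the loop is not in $F^+$, the holes are exchanged. Otherwise the lifts have opposite classes, as do the boundaries of the holes, so their contributions add up.

(ii) This follows from (i), since a symplectic map that fixes $[a]^\perp$ pointwise is a power of $V_{[a]}$.

(iii) Let $c$ be as in (B), and push it across an arc $a$ that it encloses, obtaining $c'$. Then $T_c^2T_{c'}^{-2}\in K_a$. Repeat until only one point is enclosed.

(iv) Pull $a$ back along the first leg, push it out along the second, and adjust by a power of $\sigma_a$. The half twists about a star of legs, together with $\sigma_a$, generate $G$. Finally, $\sigma_a$ lies in the group generated by the half twists about two legs that bound an empty triangle with $a$.

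(v) Let $y_2\subset\Delta$ be a leg of $y_1\subset\Delta$. Let $d_i$ bound a $4$-disk containing $b\cup y_i$, and put $t_i=T_{d_i}\sigma_b^{-2}\sigma_{y_i}^{-2}$. This is a slide of both $b$ and $y_i$, and it acts as $V_{[b],\pm2[y_i]}$. Apply \eqref{heis}, exchanging the indices if necessary.
\end{proof}

\begin{prop}\label{trans}
\begin{itemize}
\item[(i)] For any $x\in H$, every $5$-disk contains a $3$-disk orthogonal to $x$.
\item[(ii)] Let $b$ be an arc and let $\rho$ be a system of $p\le g-4$ disjoint $3$-disks orthogonal to $x=[b]$. There is an $x$-arc disjoint from $\rho$, and any two such arcs are related by an element of $N_\rho$.
\item[(iii)] Let moreover $y$ be an arc disjoint from $b$ and from $\rho$. There is an $x$-arc disjoint from $\rho\cup y$, and any two such arcs are related by an element of $N_\rho\cap N_y$.
\end{itemize}
\end{prop}

\begin{proof}
(i) The projection of $x$ to the lattice of the $5$-disk is a multiple of a primitive vector $v$. By (A), $v$ is the class of an arc or of a lift of the boundary of a $4$-disk. Choose a $3$-disk disjoint from this arc or curve.

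By \eqref{collapse} we may prove (ii) and (iii) after collapsing $\rho$. Orthogonality modulo $2$ shows that the endpoints of $b$ are not in $\rho$. After the collapse, $x$ is still primitive and congruent modulo $2$ to the class of an arc. In (iii), $x$ and $[y]$ still span a direct summand.

(ii) Existence follows from (A). Two $x$-arcs $b_1,b_2$ have the same endpoints, so $b_2=f(b_1)$ with $f$ pure. We choose the sign of the action of $f$ so that it fixes $x$. By (A), after composing $f$ with a pure braid supported away from $b_1$, it acts trivially on $x^\perp/x$. Being of level two, it then acts like a slide of $b_1$, by Proposition~\ref{basic}. Hence $f\in NG_{b_1}$.

(iii) Forget $y$ and let $\bar x\in H'$ be the image of $x$. As in (ii) there is an $\bar x$-arc in $S'$. Drawn in $S$, it has class $x+2k[y]$, and a slide of $y$ reduces $k$ to zero. Now let $b_1,b_2$ be $x$-arcs disjoint from $y$. By (ii) in $S'$ and the surjectivity of $N_y\to N'$, we may assume that they are isotopic in $S'$. Then $b_2=f(b_1)$ for a slide $f$ of $y$. Some loop outside $F^+$ is disjoint from $b_1$, so we may assume $f\in F^+$. Then $h(f)\in\bar x^\perp$. The loops in $F^+$ disjoint from $b_1$ realize all of $\bar x^\perp$, so $f\in K_yG_{b_1}$.
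\end{proof}

Tavgen' \cite{Ta} proved that $\Sp_{2k}(\Z)$, for $k\ge2$, is a product of finitely many elementary root subgroups. Each root element is a product of powers of commuting transvections. So this group is a product of finitely many cyclic groups $\langle V_v\rangle$.

\begin{prop}\label{bounded}
Let $g\ge4$ and let $b$ be an arc. There are half twists $\sigma_1,\dots,\sigma_l\in G_b$ such that
$$P_b\subset K_b\langle\sigma_1\rangle\cdots\langle\sigma_l\rangle,\qquad G_b=N_b\langle\sigma_1\rangle\cdots\langle\sigma_l\rangle .$$
\end{prop}

\begin{proof}
Call a set \emph{short} if it lies in a finite product of cyclic groups generated by half twists. The groups $G_b$ and $G'$ are generated by half twists, so their finite subsets are short.

Choose arcs $e_i$ disjoint from $b$ whose classes form a basis of $H'$, and slides $u_i$ of $b$ with $\langle h(u_i),[e_i]\rangle=1$. The slide $[\sigma_{e_i}^k,u_i]$ has image $\pm k[e_i]$ under $h$. So $P_b$ is short modulo $K_b$.

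It remains to show that $G'/N'$ is short. It contains the image of the level two subgroup. By Tavgen's theorem, it therefore lies in a product of a finite subset of $G'/N'$ and finitely many groups $\langle V_v^8\rangle$. For each such $v$, take arcs $a_1,a_2$ with $\langle[a_1],[a_2]\rangle=1$ in a $3$-disk of $S'$ orthogonal to $v$. By \eqref{heis},
$$V_v^{\pm8k}=[V_{[a_1],2kv},V_{[a_2],2v}].$$
The two factors are induced by slides of $a_1$ and of $a_2$, which are short modulo $N'$ by the first part.
\end{proof}

\section{Disks and lassos}\label{complexes}

In this section we fix an arc $b$ and put $x=[b]$. For an arc $y$ disjoint from $b$, let $D$ be the $2g$-disk obtained by removing a small neighborhood of $y$. For $W=S$ or $W=D$, let $\V(W)$ be the complex whose simplices are the systems of disjoint $3$-disks in $W$ orthogonal to $x$.

Skipper and Wu \cite[Section 3]{SW} proved that the complex of systems of disjoint $k$-disks in a surface with $n$ marked points is $(\lfloor\frac{n+1}{2k-1}\rfloor-2)$-connected. We combine this with an argument of Putman \cite{Pu}.

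\begin{prop}\label{vanish}
Suppose that $W$ has $n$ marked points. Then $\V(W)$ is connected if $n\ge17$ and simply connected if $n\ge26$.
\end{prop}

\begin{proof}
The complex $\mathcal B$ of $5$-disks in $W$ has this connectivity. Proposition~\ref{trans}(i) gives a simplicial map $r\colon\mathcal B\to\V(W)$ with $r(B)\subset B$. Every vertex of $\V(W)$ is adjacent to the image of $r$, which proves the first claim.

Given an edge loop $(\Delta_i)$, choose $5$-disks $B_i$ disjoint from $\Delta_i\cup\Delta_{i+1}$. Join $B_{i-1}$ to $B_i$ by a path of $5$-disks disjoint from $\Delta_i$; this is possible because $n-3\ge17$. We obtain a loop in $\mathcal B$ whose image under $r$ is homotopic to the given loop.
\end{proof}

\begin{prop}\label{amalgam}
Let $\mathcal L$ be the complex of $3$-disks disjoint from $b$. If $g\ge8$, then $N$ is generated by $N_b$ and the groups $N_\Delta$, where $\Delta$ is a vertex of $\mathcal L$. If $g\ge12$, then $N$ is obtained from the free product of these groups by the following relations:
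\begin{itemize}
\item[(1)] identify the two copies of $N_\Delta\cap N_{\Delta'}$, for $\Delta$ and $\Delta'$ disjoint;
\item[(2)] identify the two copies of $N_\Delta\cap N_b$;
\item[(3)] for $n\in N_b$, identify $nN_\Delta n^{-1}$ with $N_{n(\Delta)}$.
\end{itemize}
\end{prop}

\begin{proof}
The group $N$ acts on $\V(S)$, and stabilizers fix their simplices pointwise by (A). By Proposition~\ref{trans}(ii), each simplex of dimension at most two is $N$-equivalent to a simplex of $\mathcal L$. If $n\in N$ takes one such simplex $\rho$ of $\mathcal L$ to another, $\rho'$, then $b$ and $n(b)$ are $x$-arcs disjoint from $\rho'$. So $\rho$ and $\rho'$ are $N_b$-equivalent. Thus $\mathcal L/N_b$ and $\V(S)/N$ have the same $2$-skeleton.

Now apply Brown's presentation for a group acting on a simply connected complex \cite{Br1}; its generators already generate when the complex is connected. They are the vertex stabilizers and one element for each orbit of edges. We can choose all representatives in $\mathcal L$ and all auxiliary elements in $N_b$. The edge relations then follow from (1) and (3), and the relations of the triangles follow from (2) and the relations of $N_b$. Since $\mathcal L$ is connected, Brown's generators also generate the group described in the statement.
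\end{proof}

Let $I$ be either $\partial D$ or an interval in $\partial D$. A \emph{lasso} is an arc in $D$ together with a \emph{tether}, that is, an embedded path from an interior point of the arc to $I$ which otherwise avoids the arc, the boundary and the marked points. During isotopies the foot of the tether may move in $I$. A system of disjoint lassos is \emph{balanced} if it is disjoint from some $x$-arc in $D$. Balanced systems of at most three lassos are the simplices of a complex $\La$.

Let $z\subset D$ be an arc disjoint from some $x$-arc in $D$. We denote by $\La_z\subset\La$ the subcomplex of the systems $\rho$ disjoint from $z$ such that $\rho\cup z$ is disjoint from an $x$-arc in $D$. The next proof adapts the flow argument for arc complexes, in the form used in \cite{BF}.

\begin{prop}\label{lasso}
\begin{itemize}
\item[(i)] If $g\ge9$, then $\La$ is connected.
\item[(ii)] If $g\ge11$ and $I=\partial D$, then $\La_z$ is connected and each of its loops is null-homotopic in $\La$.
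\end{itemize}
\end{prop}

\begin{proof}
Let $D^z$ be obtained from $D$ by forgetting the endpoints of $z$, and let $\bar x$ be the image of $x$ in $[z]^\perp/[z]$. We make three observations.

(a) \emph{A system $\rho$ disjoint from $z$ lies in $\La_z$ if and only if it is balanced in $D^z$ with respect to $\bar x$.} Indeed, an $\bar x$-arc disjoint from $\rho$ can be drawn in $D\setminus(\rho\cup z)$. Its class is $x+2k[z]$, and a slide of $z$ supported away from $\rho$ reduces $k$ to zero.

(b) Let $v$ be a vertex of $\La_z$ and $\alpha$ an embedded path from $z$ to $v$, otherwise disjoint from both. The \emph{finger move} along $\alpha$ pushes $v$ across $z$ and gives a lasso $v'$. Removing a neighborhood of $v\cup\alpha\cup z$ from $D$ leaves a $(2g-4)$-disk $D''$. This is also the disk obtained by cutting $D^z$ along $v$. The homology of its double cover injects into that of the double cover of $D^z$, and $\bar x$ is the class of an arc in $D''$. By (a), \emph{a balanced system of one or two lassos in $D''$ spans a simplex of $\La_z$ with $v$, and also with $v'$.} In particular $v$ and $v'$ have a common neighbor in $\La_z$.

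(c) Choose a balanced lasso $w$ whose arc is $z$. \emph{If a simplex $\rho$ of $\La_z$ is disjoint from $w$, then $\rho\cup w$ is balanced.} To see this, take an $x$-arc disjoint from $\rho\cup z$ and push it off the tether of $w$, across $z$. Its class changes by a multiple of $[z]$. This multiple is zero, because $x$ is carried by the double cover of $D\setminus w$, whose homology injects into $[z]^\perp/[z]$.

Any finite collection of lassos disjoint from $z$ can be made disjoint from $w$ by finger moves along the tether of $w$, taking each time the crossing closest to $z$. By (b) and (c), all vertices of $\La_z$ lie in the component of $w$ in $\La$.

For a vertex $\Delta$ of $\V(D)$, consider the lassos $v$ disjoint from $\Delta$ such that $v\cup\Delta$ misses an $x$-arc. Taking $z\subset\Delta$, we see that they lie in one component of $\La$. By Proposition~\ref{trans}(iii), adjacent vertices of $\V(D)$ have such a lasso in common. Every vertex of $\La$ arises in this way, so (i) follows from Proposition~\ref{vanish}.

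Now let $g\ge11$ and $I=\partial D$. Then (i) applies to $D^z$ and to $D''$. Two vertices of $\La_z$ that are isotopic in $D^z$ differ by finger moves, so $\La_z$ is connected by (a) and (b).

Represent an edge loop $(v_i)$ of $\La_z$ by lassos in general position, consecutive ones being disjoint, and perform the finger moves along the tether of $w$. When $v_i$ is replaced by $v_i'$, its two neighbors are balanced lassos in $D''$. Join them by a path in the lasso complex of $D''$. By (b), this path lies in the links of both $v_i$ and $v_i'$, so the homotopy class of the loop does not change. At the end the loop lies in the link of $w$, by (c).
\end{proof}

\section{Generators of $\SI_g$}\label{gen}

We first recall the invariants $\Sigma^1$ and $\Sigma^2$. Let $\Pi$ be finitely generated and let $\chi\colon\Pi\to\R$ be a nonzero homomorphism, regarded as a height function. Then $\chi\in\Sigma^1(\Pi)$ if the sublevel sets of $\chi$ in the Cayley graph are connected. If $\Pi$ is finitely presented, then $\chi\in\Sigma^2(\Pi)$ if moreover there is $C$ such that every loop of height at most $\ell$ in the Cayley complex bounds a disk of height at most $\ell+C$. We need the following facts \cite{BNS,Re,Br2}.

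\begin{itemize}
\item[($\Sigma$a)] The sets $\Sigma^1$ and $\Sigma^2$ are open in the sphere of characters.
\item[($\Sigma$b)] A normal subgroup with abelian quotient is finitely generated (resp.\ finitely presented) if and only if all nonzero characters vanishing on it lie in $\Sigma^1$ (resp.\ $\Sigma^2$).
\item[($\Sigma$c)] We have $\chi\in\Sigma^1(\Pi)$ if and only if every $\chi$-tree has an invariant line.
\end{itemize}

Here a \emph{$\chi$-tree} is an $\R$-tree on which $\Pi$ acts by isometries, fixing an end and shifting the height towards that end by $\chi$. The lines issuing from the end form an ultrametric space, in which the distance of two lines is the exponential of the height where they merge. An element $f$ multiplies distances by $e^{\chi(f)}$. If $\chi(f)\ne0$, then $f$ has a unique fixed point $A(f)$, and
\begin{equation}\label{disp}
d(p,fp)=\max(1,e^{\chi(f)})\,d(p,A(f)).
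\end{equation}
We say that a group, not necessarily finitely generated, is \emph{$\chi$-connected} if each of its finite subsets lies in a finitely generated subgroup $\Pi$ with $\chi|_\Pi\in\Sigma^1(\Pi)$.

Fix an arc $y$, and use the notation $S',N',H',F$ for it. The group $N_y$ embeds in $G_y/\langle\sigma_y\rangle$, and we put
$$E=F^+N_y\subset G_y/\langle\sigma_y\rangle .$$
By Proposition~\ref{basic}, $h$ extends to a surjection $E\to H'$ with kernel $N_y$. For a homomorphism $Q\to N'$ consider the fiber products
$$\Pi(Q)=E\times_{N'}Q,\qquad M(Q)=N_y\times_{N'}Q .$$
They are extensions of $Q$ by $F^+$ and by $K_y$, and $\Pi(Q)/M(Q)=H'$. We regard a character of $H'$ as a character of $E$ and of each $\Pi(Q)$. We will use twice the following remark.

\begin{quote}
$(*)$ A nonempty open $G_y$-invariant subset of the sphere of characters of $H'$ is the whole sphere.
\end{quote}

Indeed, if $\chi(v)\ne0$, the even powers of $V_v$ move the direction of $\chi$ arbitrarily close to those of $\pm\langle\cdot,v\rangle$. These directions are dense, so every orbit is dense by (A).

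For a disk $Y\subset S'$ containing $*$, let $F_Y^+\subset F^+$ and $E_Y\subset E$ be the subgroups of loops contained in $Y$ and of elements supported in $Y$.

\begin{prop}\label{four}
Let $\chi\colon H'\to\R$ be injective and let $Y\subset S'$ be a $4$-disk containing $*$. There is a finite subset of $E_Y\cap N_y$ with the following property. If a subgroup of some $\Pi(Q)$ contains $F_Y^+$ and a preimage of each element of this subset, then $F_Y^+$ has an invariant line in each of its $\chi$-trees. In particular $E_Y$ is $\chi$-connected.
\end{prop}

\begin{proof}
Let $\gamma_1,\dots,\gamma_4$ be standard loops around the marked points of $Y$. The braid group $B_4=\langle s_1,s_2,s_3\rangle$ acts on them by Artin's formulas and fixes $\partial=\gamma_1\gamma_2\gamma_3\gamma_4$. The orbit of $\gamma_1\gamma_2$ contains $\gamma_i\gamma_j$ for $i<j$, as well as $\gamma_2^{-1}\gamma_1\gamma_2\gamma_3$ and $\gamma_2\gamma_3\gamma_4\gamma_3^{-1}$. The group generated by this orbit thus contains all $\gamma_i^{-1}\gamma_j$ and all $\gamma_i\gamma_j^{-1}$, and so it is $F_Y^+$. Choose a finite generating subset $\mathcal O$ of the orbit and put
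$$o=A(\partial),\qquad\delta=\max_{t\in\mathcal O}d(o,A(t)).$$
We will show that $\delta=0$. Constants $C$ depend only on $\chi$ and on the choices just made. By \eqref{disp}, each fixed $w\in F_Y^+$ satisfies $d(o,wo)\le C\delta$, and also $d(o,A(w))\le C\delta$ when $\chi(w)\neq0$.

Let $t\in\mathcal O$. After changing the standard loops by a braid, $t=\gamma_1\gamma_2$. Put $\eta=\gamma_3\gamma_4$ and write $w'=\gamma_2^{-1}w\gamma_2$, so that $\chi(w')=-\chi(w)$. Choose an integer $k$ with $\varepsilon=e^{k\chi(t)}<1$. The element
$$\tau=s_1^{2k}(s_2s_3)^6s_1^{-2k}\in N_y$$
commutes with $\partial$ and conjugates $\eta$ by $\xi^2$, where $\xi=t^k\gamma_2t^{-k}\eta$. We include $\tau'$ in our finite set. It commutes with $\partial'$, and $\zeta^{-1}\tau'$ commutes with $\eta'$, where
$$\zeta=(\xi^2)'=t'^{\,k}\,t^{-k}\,\eta\,t^k\,\gamma_2^2\,t'^{\,-k}\,\eta' .$$
The same commutation relations hold for any preimage of $\tau'$.

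Take a ball $B$ of radius $C\delta$ about $o$ that contains $A(\partial')$, $A(\eta')$, $A(t)$, $A(t')$, $\eta'o$ and $\gamma_2^2o$. The elements $\tau'$, $\zeta^{-1}\tau'$ and $\gamma_2^2$ are isometries, and each sends a point of $B$ into $B$. So they preserve $B$, and hence so does $\zeta$. The contractions $t^k$ and $t'^{\,-k}$ map $B$ into itself. Now apply to $o$ the identity
$$t^k\,t'^{\,-k}\zeta=\eta\;t^k\,\gamma_2^2\,t'^{\,-k}\eta' .$$
It shows that $\eta$ sends a point of $t^kB$ into $t^kB$, which is the ball of radius $\varepsilon C\delta$ about $A(t)$. By \eqref{disp}, $A(\eta)$ lies in this ball. Since $\partial=t\eta$, applying \eqref{disp} again gives $d(A(t),o)\le C\varepsilon\delta$, with $C$ independent of $k$.

For each $t\in\mathcal O$ choose $k$ so that $C\varepsilon\le1/2$. Then $\delta\le\delta/2$, as required. The last assertion follows from ($\Sigma$c), because $F_Y^+$ is normal in $E_Y$ and its invariant line is unique.
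\end{proof}

\begin{prop}\label{sigma1}
There is a finite subset of $N'$ such that $M(Q)$ is finitely generated whenever $Q$ is finitely generated and its image contains this subset. In particular $K_y$ lies in a finitely generated subgroup of $N_y$.
\end{prop}

\begin{proof}
Let $\Omega$ be the set of characters of $H'$ that lie in $\Sigma^1(\Pi(\Psi))$ for some finitely generated free group $\Psi$ mapping to $N'$. This set is open and $G_y$-invariant.

It contains every injective $\chi$. Indeed, choose standard free generators of $F$. The disks $Y$ spanned by four of them give groups $F_Y^+$ that generate $F^+$. If two such disks share two generators, their groups share an element with $\chi\ne0$. So, for $\Psi$ large enough, the lines given by Proposition~\ref{four} coincide. This line is invariant under $\Pi(\Psi)$, since $F^+$ is normal. By $(*)$, $\Omega$ is the whole sphere.

If the image of $Q$ contains that of $\Psi$, there is a homomorphism $\Pi(\Psi)\to\Pi(Q)$ over $E$ which is the identity on $F^+$. By ($\Sigma$c) and the normality of $F^+$, a character of $H'$ in $\Sigma^1(\Pi(\Psi))$ also lies in $\Sigma^1(\Pi(Q))$. We conclude by compactness of the sphere and ($\Sigma$b).
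\end{proof}

\begin{prop}\label{fg}
The group $N$ is finitely generated for $g\ge8$. The group $N_y$ is finitely generated for $g\ge9$.
\end{prop}

\begin{proof}
The second claim follows from the first, since $N_y=M(N')$. Call a set $U\subset G$ \emph{mild} if the $U$-conjugates of any finitely generated subgroup of $N$ all lie in one finitely generated subgroup of $N$. Finite sets, the groups $K_a$, and products of mild sets are mild.

We first show that $\langle\sigma_b\rangle$ is mild. By Proposition~\ref{amalgam} it suffices to consider the conjugates of an element $n\in N_\Delta$ with $\Delta$ disjoint from $b$, since $\sigma_b$ centralizes $N_b$. Use Proposition~\ref{basic}(v). We have $t_i^{\pm1}nt_i^{\mp1}\in K_{y_i}n$, and $t_i$ fixes $b$. Hence $\sigma_b^8n\sigma_b^{-8}\in LnL$, where $L$ is generated by one element of $N_b$ and by four groups $K_a$ with $a$ disjoint from $b$. The group $L$ is normalized by $\sigma_b$, so $\sigma_b^{8k}n\sigma_b^{-8k}\in LnL$ for all $k\in\Z$. By Proposition~\ref{sigma1}, $L$ lies in a finitely generated subgroup. This proves our assertion.

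By Proposition~\ref{bounded}, $P_b$ is mild. Fix one leg $e_q$ of $b$ for each free endpoint $q$. If $e$ is a leg and $f\in G_b$, Proposition~\ref{basic}(iv) gives $f\sigma_ef^{-1}=u\sigma_{e_q}u^{-1}$ with $u\in P_b$. So the set $\{fwf^{-1}:f\in G_b\}$ is mild for every $w\in G$.

Let $U\subset N$ be a subgroup normalized by $G_b$ and contained in a finitely generated subgroup of $N$. The identity
$$f(wUw^{-1})f^{-1}=(fwf^{-1})\,U\,(fwf^{-1})^{-1}$$
shows that the $G_b$-conjugates of $wUw^{-1}$ lie in one finitely generated subgroup. For $U=K_b$ we find that all $K_a$ with $a$ disjoint from $b$ lie in one finitely generated subgroup. Together with $K_b$ they generate a group containing $N_b$, by (B) for $N'$ and the proof of Proposition~\ref{basic}(iii). So we can take $U=N_b$, and all $N_a$ with $a$ disjoint from $b$ lie in one finitely generated subgroup. Together with $N_b$ they generate $N$, by Proposition~\ref{amalgam}.
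\end{proof}

\section{Relations among admissible slides}\label{rel}

From now on $g\ge13$. The aim of this section is the analogue of Proposition~\ref{sigma1} for relations. We will measure the failure of the $\Sigma^2$ condition by a number which changes boundedly under the powers of a half twist, but linearly under the powers of a slide.

Let $\Psi$ be a finitely generated free group mapping onto $N'$, with kernel normally generated by $c_1,c_2,\dots$. Let $Q_r$ be the quotient of $\Psi$ by the first $r$ of these. The group $\Pi(\Psi)\cong F^+\rtimes\Psi$ is finitely presented. A presentation of $\Pi(Q_r)$ is obtained by adding the relators $(1,c_i)$ for $i\le r$; note that these elements of $\Pi(\Psi)$ centralize $F^+$. Let $X_r$ be the Cayley graph of $E$ with $2$-cells attached along the relators of $\Pi(Q_r)$. Its universal cover is the Cayley complex of $\Pi(Q_r)$. The union $X$ of the $X_r$ is simply connected, and $E$ acts freely on it.

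Fix a nonzero character $\chi$ of $H'$, and a continuous height function on $X$ which each $f\in E$ shifts by $\chi(f)$. The height of a path or of a disk is the maximal height of its points. For $\Gamma\subset E$, a \emph{$\Gamma$-complex} is a $\Gamma$-invariant subcomplex of $X$ with finitely many orbits of cells.

Let $\Gamma\subset\Lambda\subset E$ be subgroups and let $Z$ be a $\Gamma$-complex. Let $\alpha\colon\Lambda\to E$ be a homomorphism with $\chi\alpha=\chi$, and choose an $\alpha$-equivariant cellular map $\bar\alpha\colon X\to X$. On $Z$ it changes heights by a bounded amount. For $r$ large, so that $\bar\alpha(Z)\subset X_r$, let $\nu_r(Z,\alpha)\in[-\infty,\infty)$ be the infimum of the numbers $a$ for which there is a constant $C$ with the following property.

\begin{quote}
For all $\ell\le L$, if a loop in $Z$ of height at most $\ell$ bounds a disk in $Z$ of height at most $L$, then its image under $\bar\alpha$ bounds a disk in $X_r$ of height at most $\max(L+a,\ell+C)$.
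\end{quote}

This number does not decrease when $Z$ is enlarged, and it does not change when $Z$ is translated by an element of $\Lambda$. Any two maps $Z\to X$ that are equivariant for $\alpha|_\Gamma$ are equivariantly homotopic on the $1$-skeleton, inside some $X_r$. Such a homotopy changes heights by a bounded amount. Hence, \emph{for large $r$, the number $\nu_r(Z,\alpha)$ depends only on $\alpha|_\Gamma$.}

We write $\alpha_f$ for conjugation by $f$. For $t\in E$ we can take $\bar\alpha_t$ to be the translation by $t$. Thus, for large $r$,
\begin{equation}\label{inner}
\nu_r(Z,\alpha_t)=\nu_r(Z,\id)+\chi(t).
\end{equation}

\begin{prop}\label{control}
Let $\Gamma\subset\Lambda\subset E$, and let $Z$ be a $\Gamma$-complex with an invariant triangulation. Suppose that each simplex $c$ is assigned a $\chi$-connected subgroup $\Gamma_c\subset\Lambda$, in such a way that $\Gamma_{fc}=f\Gamma_cf^{-1}$ for $f\in\Gamma$, and $\Gamma_c\subset\Gamma_{c'}$ for $c\subset c'$. Then there are a constant $C$ and $\Gamma_c$-complexes $Z_c$, where $c$ ranges over finitely many triangles, such that
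$$\nu_r(Z,\alpha)\le C+\max_c\nu_r(Z_c,\alpha)$$
for every $\alpha$ as above and all large $r$. The constant $C$ does not depend on $\alpha$ or $r$.
\end{prop}

\begin{proof}
We first note a property of a $\chi$-connected subgroup $\Gamma'\subset E$.

\begin{quote}
(P) Each $\Gamma'$-complex $Z'$ lies in a $\Gamma'$-complex $Z''$ for which there is $C$ as follows. A path in $Z'$ of height at most $L$, with endpoints of height at most $\ell\le L$, is homotopic to a path of height at most $\ell+C$. The homotopy fixes the endpoints, lies in $Z''$ and has height at most $L+C$.
\end{quote}

Indeed, by cocompactness, every path in $Z'$ follows within bounded distance a translate of an edge path in the Cayley graph of a fixed finitely generated subgroup. We may assume that $\chi$ lies in $\Sigma^1$ of this subgroup. Take an element $t$ in it with $\chi(t)$ very negative. For each generator $s$, join $t$ to $st$ in the Cayley graph by a path of height at most $\min(0,\chi(s))-1$. Together with the edge from $1$ to $s$ and two translates of a path from $1$ to $t$, this forms a loop. Add to $Z'$ the orbits of disks bounded by these finitely many loops, and of the finitely many disks needed to compare paths with edge paths. Using them we can lower an edge path by $1$, dragging its endpoints along $t$. Repeating this proves (P).

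We now choose $\Gamma_c$-complexes $Z_c$ for all simplices $c$, equivariantly under $\Gamma$. For a vertex $v$, take $t\in\Gamma_v$ with $\chi(t)<0$ and a path from $v$ to $tv$. Its translates by the powers of $t$ form a descending ray from $v$, and we let $Z_v$ contain this ray. For an edge $e=vw$, apply (P) to a $\Gamma_e$-complex containing $e\cup Z_v\cup Z_w$, and call the result $Z_e$. For a triangle $c$, let $Z_c$ contain $c$ and the complexes of its edges.

Consider a loop of height at most $\ell$ that bounds a disk of height at most $L$ in $Z$. At the cost of increasing $\ell$ and $L$ by a constant, both are simplicial. Move each vertex down its ray until it has height at most $\ell$. By (P), replace each edge $e$ by a path of height at most $\ell+C$ in $Z_e$ between the new vertices. The edges of the boundary loop are left unchanged. The new boundary of a triangle $c$ has height at most $\ell+C$ and bounds a disk of height at most $L+C$ in $Z_c$. The given loop is a product of conjugates of these new boundaries, by paths of height at most $\ell+C$. Applying $\bar\alpha$ gives the inequality.
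\end{proof}

Put $m_r=\nu_r(X_0,\id)\le0$, computed with the identity map. It is a nonincreasing function of $r$.

\begin{prop}\label{crit}
For each $s$ there is $C_s$ such that $\nu_r(X_s,\id)\le m_r+C_s$ for all $r\ge s$. Moreover, $\chi\in\Sigma^2(\Pi(Q_r))$ if and only if $m_r=-\infty$.
\end{prop}

\begin{proof}
By Proposition~\ref{sigma1} and ($\Sigma$b), $\chi$ lies in $\Sigma^1(\Pi(Q_r))$ for all $r\ge0$. Working in the universal cover of $X_0$, we see that (P) holds with $Z'=Z''=X_0$.

Take $t\in F^+$ with $\chi(t)<0$. The commutator of $t$ with the relator $(1,c_i)$ bounds a disk in $X_0$. So a $2$-cell of $X_s$ outside $X_0$ can be replaced by an arbitrarily low copy of itself and an annulus in $X_0$, whose height exceeds that of the cell by at most a constant. Do this in a given disk, and then lower its $1$-skeleton inside $X_0$ as in the previous proof, leaving the low cells unchanged. This gives the inequality.

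If $m_r=-\infty$, then $\nu_r(X_r,\id)=-\infty$. So the height $L$ of a disk bounded by a loop of height at most $\ell$ can be reduced to $\max(L-1,\ell+C)$, and by iteration to $\ell+C$. Lifting to the universal cover gives $\chi\in\Sigma^2(\Pi(Q_r))$. The converse is immediate from the definitions.
\end{proof}

\begin{thm}\label{stab}
If $g\ge13$, the group $M(Q_r)$ is finitely presented for all large $r$.
\end{thm}

\begin{proof}
Suppose first that $\chi$ is injective on $H'$. Let $b$ be an arc disjoint from $y$, put $x=[b]$, and let $\bar x$ be its image in $H'$. The normal subgroup $\Lambda=h^{-1}(\bar x^\perp)$ of $E$ preserves $\pm x$, by Proposition~\ref{basic}(i). So it acts on $\V(D)$, and on $\La$ with $I=\partial D$. Conjugation by $\sigma_b$ preserves $\Lambda$ and $\chi|_\Lambda$.

\medskip
\noindent\emph{Claim. For each $\Lambda$-complex $Z$ there are a $\Lambda$-complex $Z'$ and a constant $C$ such that
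\begin{equation}\label{twist}
\nu_r(Z,\alpha\circ\alpha_{\sigma_b^j})\le\nu_r(Z',\alpha)+C
\end{equation}
for all $\alpha\colon\Lambda\to E$ preserving $\chi$, all $j\in\Z$, and all $r$ large in terms of $\alpha$ and $j$.}
\medskip

Let $\rho$ be a simplex of $\V(D)$ with at most three vertices, and let $\Lambda_\rho$ be its stabilizer. The kernel of $h$ on $\Lambda_\rho$ is $N_\rho\cap N_y$. This is finitely generated by \eqref{collapse} and Proposition~\ref{fg}, because $g-3\ge9$. The group $\Lambda_\rho$ contains the slide around an $x$-arc disjoint from $\rho$, so $\chi$ does not vanish on it. By ($\Sigma$b), $\Lambda_\rho$ is $\chi$-connected. For the same reason, so is $\Lambda$.

Since $\V(D)$ is simply connected, there is an equivariant simplicial map from a triangulation of $Z$ to $\V(D)$. A simplex of the barycentric subdivision is a chain of simplices. Assign to it the stabilizer of the image of its smallest member. Proposition~\ref{control} then reduces the claim to the same inequality for finitely many $\Lambda_\Delta$-complexes, where $\Delta$ is a vertex of $\V(D)$.

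Let $Z_1$ be such a complex and let $z$ be an arc in $\Delta$. The group $\Lambda_\Delta$ acts trivially on $H(\Delta)\subset H'$, so it fixes $z$ and preserves $\La_z$. By Proposition~\ref{lasso}(ii), there is an equivariant map from the $1$-skeleton of $Z_1$ to $\La_z$, and it extends to an equivariant map $Z_1\to\La$. We make this map simplicial and assign subgroups as follows.
\begin{itemize}
\item If a simplex maps to a single lasso, take the cyclic group generated by the loop around that lasso.
\item If it maps to two or three lassos, take $E_Y$, where $Y$ is a regular neighborhood of $*$ and of these lassos.
\end{itemize}
These groups lie in $\Lambda$, since they are supported away from an $x$-arc. The cyclic groups are $\chi$-connected because $\chi$ is injective. For two lassos $E_Y$ is $\chi$-connected by Proposition~\ref{four}. For three lassos, the same follows by comparing the lines of the $4$-disks in $Y$, as in the proof of Proposition~\ref{sigma1}.

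So Proposition~\ref{control} applies again. It bounds $\nu_r(Z_1,\cdot)$ in terms of finitely many $\Gamma_c$-complexes $Z_c$, where each $\Gamma_c$ is supported away from an $x$-arc. By Proposition~\ref{trans}(iii), after translating $Z_c$ by an element of $N_y\subset\Lambda$ we may assume that this arc is $b$. Then $\sigma_b$ centralizes $\Gamma_c$, and so for large $r$
$$\nu_r(Z_c,\alpha\circ\alpha_{\sigma_b^j})=\nu_r(Z_c,\alpha).$$
The claim follows, with $Z'$ the union of the $\Lambda$-translates of all the $Z_c$.

\medskip
Choose $u\in F^+$ with $\langle h(u),\bar x\rangle=1$ and put $b'=u(b)$. This arc has the same class in $H'$ as $b$. So it defines the same group $\Lambda$, and the claim holds for it too. The element
$$t_j=\sigma_b^j\sigma_{b'}^{-j}=[\sigma_b^j,u]$$
lies in $F^+$, and $\chi(t_j)=\pm j\chi(\bar x)$.

Apply Proposition~\ref{control} to the $E$-complex $X_0$, assigning $\Lambda$ to every simplex. We obtain a $\Lambda$-complex $Z$ with $m_r\le\nu_r(Z,\id)+C$. Now use \eqref{inner}, then \eqref{twist} for $b'$ and for $b$, and finally Proposition~\ref{crit}. For $r$ large in terms of $j$ we get
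\begin{align*}
m_r+\chi(t_j)&\le\nu_r(Z,\alpha_{t_j})+C\le\nu_r(Z',\alpha_{\sigma_b^j})+C'\\
&\le\nu_r(Z'',\id)+C''\le m_r+C'''.
\end{align*}
Neither the complexes nor the constants depend on $j$ or $r$. Choosing $j$ with $\chi(t_j)>C'''$ forces $m_r=-\infty$. Hence $\chi\in\Sigma^2(\Pi(Q_r))$ for large $r$.

Finally, let $\Omega$ be the set of characters of $H'$ that lie in $\Sigma^2(\Pi(Q))$ for some finitely presented $Q$ mapping onto $N'$. It is open, $G_y$-invariant and nonempty, so it is the whole sphere by $(*)$. Proposition~\ref{crit} holds for any choice of $\Psi$ and of the $c_i$. So membership in $\Sigma^2(\Pi(Q))$ persists when $Q$ is replaced by a finitely presented quotient over $N'$. Every such $Q$ maps onto $Q_r$ for large $r$. By compactness, all nonzero characters of $H'$ lie in $\Sigma^2(\Pi(Q_r))$ for large $r$, and ($\Sigma$b) completes the proof.
\end{proof}

\section{Finite presentability and the Burau representation}\label{pres}

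In this section we control all relations of $N$ by moving them, first with a half twist and then with the whole stabilizer of an arc.

Fix a finitely generated free group $\Phi$ mapping onto $N$. The elements of the kernel are called \emph{relations}. A normal subgroup $R$ of $\Phi$ is \emph{small} if it lies in the normal closure of finitely many relations. A homomorphism $\Gamma\to N$ \emph{lifts} if it factors through $\Phi/R\to N$ for some small $R$. We will repeatedly use two elementary facts. A homomorphism that factors through a finitely presented group lifts. If $\Gamma$ is finitely generated, two lifts of the same homomorphism agree after $R$ is enlarged.

For $f\in G$ choose an endomorphism $\hat f$ of $\Phi$ inducing conjugation by $f$ on $N$. For $j<0$, we let $\hat f^{\,j}$ denote the corresponding power of $\widehat{f^{-1}}$. Let $J$ be a group mapping to $G$, with a finite symmetric generating set. We call $J$ \emph{tame} if every small subgroup lies in a small subgroup which is invariant under $\hat s$ for all generators $s$.

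Two endomorphisms inducing the same outer automorphism of $N$ agree, modulo a small subgroup, up to an inner automorphism. So tameness depends only on the image of $J$ in $G/N$, and it passes to finitely generated subgroups. If $J$ is tame and finitely presented, then it acts on $\Phi/R$ for a cofinal family of small subgroups $R$.

\begin{prop}\label{ext}
Let $J\subset G$ be tame, and let $s\in G$ normalize its image in $G/N$. If $\langle s\rangle$ is tame, then so is $\langle J,s\rangle$.
\end{prop}

\begin{proof}
Let $W$ be the monoid generated by the inner automorphisms of $\Phi$ and by the $\hat u$, for $u$ a generator of $J$. Choose a small $s$-invariant subgroup $R_1$, as large as we wish, modulo which $\hat s$ and $\hat s^{-1}$ are inverse to each other and each $\hat s^{\pm1}\hat u$ lies in $W\hat s^{\pm1}$. Let $R_2\supset R_1$ be small and $J$-invariant.

By induction on $|j|$, every element of $\hat s^jW$ is congruent modulo $R_2$ to an element of $W\hat s^j$. Indeed, for a generator $\hat u$ we first move one factor $\hat s^{\pm1}$ past $\hat u$, using the invariance of $R_1$, and then apply the induction hypothesis. The invariance of $R_2$ extends the statement to products. It follows that
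$$R=\{c\in\Phi:\hat s^j(c)\in R_2\text{ for all }j\in\Z\}$$
is invariant under $W$ and under $\hat s^{\pm1}$. It is normal, and $R_1\subset R\subset R_2$.
\end{proof}

Theorem~\ref{stab} will be used in the following form. Let $y$ be an arc, and let $\Psi$ be a finitely generated free group mapping onto $N'$. The group $M(\Psi)$ is finitely generated, and its map to $N$ factors through the finitely presented group $M(Q_r)$. So this map has a lift $\lambda$. For $f\in G_y$, conjugation by $f$ lifts to an endomorphism $f_*$ of $M(\Psi)$, which acts on the second coordinate by an endomorphism of $\Psi$. If $f\in P_y$ we take the latter to be the identity. By finite generation, for each $f$ we have
\begin{equation}\label{equiv}
\hat f\circ\lambda=\lambda\circ f_*\quad\text{modulo a small subgroup.}
\end{equation}

\begin{prop}\label{half}
For every arc $b$, the groups $\langle\sigma_b\rangle$ and $P_b$ are tame.
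\end{prop}

\begin{proof}
Put $\sigma=\sigma_b$. Let $\Gamma\subset N$ be finitely generated and normalized by $\sigma$. Choose a finitely generated free group $\Psi$ mapping onto $\Gamma$, with kernel $\mathcal C$, and endomorphisms $\tilde\sigma^{\pm1}$ of $\Psi$ inducing conjugation by $\sigma^{\pm1}$. A \emph{$\sigma$-cover} of $\Gamma$ is the quotient of $\Psi$ by the elements $\tilde\sigma^j(c)$, where $j\in\Z$ and $c$ ranges over a finite subset of $\mathcal C$. We take this subset large enough to make $\tilde\sigma$ and $\tilde\sigma^{-1}$ inverse to each other. The $\sigma$-covers are groups with an automorphism, and their direct limit is $\Gamma$. For $\Gamma=N_b$ we take $\tilde\sigma=\id$, so that its $\sigma$-covers are finitely presented.

We claim that every $\sigma$-cover of $N_\Delta$ lifts, when $\Delta$ is a $3$-disk disjoint from $b$. Let $\iota\colon\Psi\to\Phi$ cover the inclusion, and let $y\subset\Delta$ be an arc. The group $\Psi$ maps onto the corresponding $N'$, and it embeds in $M(\Psi)$ as the graph of its map to $N_\Delta$. An element $c\in\mathcal C$ goes to $(1,c)$, which is fixed by $t_*$ for every $t\in P_y$. So \eqref{equiv} gives, for each such $t$, a small subgroup modulo which $\hat t\iota(c)=\iota(c)$ for \emph{all} $c\in\mathcal C$.

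By Proposition~\ref{basic}(v), there is therefore one small subgroup modulo which $\iota(\tilde\sigma^{\pm8}c)$ is conjugate to $\iota(c)$ for all $c\in\mathcal C$. Hence, for a given $c$, all the elements $\iota(\tilde\sigma^jc)$ lie in one small subgroup. This proves the claim.

Now use Proposition~\ref{amalgam}. Each identification of type (1), (2) or (3) says that two $\sigma$-equivariant homomorphisms agree. Their source is $N_\Delta\cap N_{\Delta'}$, $N_\Delta\cap N_b$ or $N_\Delta$, and is finitely generated by \eqref{collapse} and Proposition~\ref{fg}. Select finitely many identifications and a $\sigma$-cover of each source. Form the free product of $\sigma$-covers of $N_b$ and of finitely many $N_\Delta$, with enough relations for the selected homomorphisms to lift equivariantly to it. Let $\hat N$ be its quotient in which the paired homomorphisms agree. Then $\hat N\to N$ lifts, because each free factor lifts and each source is finitely generated. Moreover $N$, with its automorphism $\sigma$, is a direct limit of such groups $\hat N$.

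Given finitely many relations, we can thus find $\hat N$ and a homomorphism $\pi\colon\Phi\to\hat N$ over $N$ which kills them and satisfies $\pi\hat\sigma^{\pm1}=\sigma^{\pm1}\pi$. Its kernel is invariant. The kernel is also small, since the composition of $\pi$ with a lift $\hat N\to\Phi/R$ is the projection once $R$ is large enough. So $\langle\sigma_b\rangle$ is tame.

Let $e_i$ and $u_i$ be as in the proof of Proposition~\ref{bounded}. The half twists about $e_i$ and $u_i(e_i)$ commute modulo $N$. By Proposition~\ref{ext}, the slide $[\sigma_{e_i},u_i]$ generates a tame group. Adjoin these slides to $\langle\sigma_b\rangle$ one at a time. Their commutators lie in $\langle\sigma_b\rangle N$, so Proposition~\ref{ext} applies at each step. Finally adjoin the twist $s$ about a $3$-disk containing $b$, which is a slide along a loop outside $F^+$. The group $\langle s\rangle$ is tame because $s^2\in N$. We obtain a tame group with the same image in $G/N$ as $P_b$.
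\end{proof}

The next proof again corrects the legs of $b$ by slides, this time at the level of relations.

\begin{prop}\label{tame}
For every arc $b$, the group $G_b$ is tame.
\end{prop}

\begin{proof}
A family of endomorphisms of $\Phi$ is \emph{bounded} if, for each small subgroup, the images of that subgroup all lie in one small subgroup. For two families of endomorphisms or of elements, we write $\approx$ if corresponding members are congruent modulo a single small subgroup. Compositions of bounded families are bounded and respect $\approx$.

Let $\sigma_1,\dots,\sigma_l$ be as in Proposition~\ref{bounded}. Put $J_i=P_b\rtimes A_i$, where $A_i$ is an infinite cyclic group mapping onto $\langle\sigma_i\rangle$ for $i\ge1$, and $A_0$ is a finitely generated free group mapping onto $N_b$. Each $J_i$ maps to $G_b$, is finitely presented, and is tame by Propositions~\ref{ext} and~\ref{half}. Write each $f\in J_i$ as a word in the generators, and let $\theta_f$ be the corresponding endomorphism. These families are bounded, and $\theta_f\theta_{f'}\approx\theta_{ff'}$ on each $J_i$. We make the same choices on $P_b$ for all $i$.

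Let $\lambda$ be the lift in \eqref{equiv} for the arc $b$, restricted to $K_b$. Take a $J_i$-invariant small subgroup modulo which \eqref{equiv} holds for the generators of $J_i$. We obtain
\begin{equation}\label{one}
\theta_f\lambda(\kappa)\approx\lambda(f\kappa f^{-1})\qquad(f\in J_i,\ \kappa\in K_b).
\end{equation}

Fix one leg $e_q$ of $b$ for each free endpoint $q$. Write each leg $e$ as $u(e_q)$ with $u\in P_b$, and put
$$\theta^\pm[e]=\theta_u\,\hat\sigma_{e_q}^{\pm1}\,\theta_{u^{-1}} .$$
These families are bounded. We claim that
\begin{equation}\label{two}
\theta_f\,\theta^\pm[e]\approx\theta^\pm[f(e)]\,\theta_f\qquad(f\in J_i,\ e\text{ a leg of }b).
\end{equation}
If $f(e)=u'(e_{q'})$, then $u'^{-1}fu$ takes $e_q$ to $e_{q'}$. The elements with this property form a coset of the stabilizer of $e_q$ in $J_i$. Individual elements cause no difficulty, so it suffices to show that $\theta_f\hat\sigma_{e_q}^{\pm1}\approx\hat\sigma_{e_q}^{\pm1}\theta_f$ as $f$ ranges over this stabilizer.

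The stabilizer is finitely generated. Indeed, it maps onto a finite index subgroup of $A_i$ by Proposition~\ref{basic}(iv). Its intersection with $P_b$ is cyclic, since it embeds in the subgroup of $F$ generated by the loop around $q$ along $e_q$. Take a $J_i$-invariant small subgroup modulo which the required commutation holds for the generators of the stabilizer. It then holds for all their products, and \eqref{two} follows.

Consider the sequences $v=(f_1,\dots,f_k)$ of a fixed length, with each entry in some $J_i$. Put $\theta_v=\theta_{f_1}\cdots\theta_{f_k}$, and let $f\in G_b$ be the product of the images of the entries. By Propositions~\ref{basic} and~\ref{fg}, the group $\Phi$ is generated modulo a small subgroup by finitely many elements of the form
$$\theta^\pm[e_1]\cdots\theta^\pm[e_p]\,\lambda(\kappa),$$
where $e_1,\dots,e_p$ are legs and $\kappa\in K_b$. By \eqref{one} and \eqref{two}, the image of such an element under $\theta_v$ is, up to $\approx$,
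$$\theta^\pm[f(e_1)]\cdots\theta^\pm[f(e_p)]\,\lambda(f\kappa f^{-1}).$$
This expression depends only on $f$. Hence $\theta_v\approx\theta_{v'}$ as $v$ and $v'$ range over the pairs of sequences with the same product.

By Proposition~\ref{bounded}, each $f\in G_b$ is the product of a sequence $v$ of length $l+1$. Put $\Theta_f=\theta_v$, with $\Theta_1=\id$. This family is bounded, and we have just shown that $\Theta_f\hat s\approx\Theta_{fs}$ for each generator $s$ of $G_b$. Given a small subgroup $R_0$, choose a small $R_1$ which contains all $\Theta_f(R_0)$ and modulo which these congruences hold. Then
$$R=\{c\in\Phi:\Theta_f(c)\in R_1\text{ for all }f\in G_b\}$$
is normal and invariant under every $\hat s$, and $R_0\subset R\subset R_1$.
\end{proof}

We recall the 1-2-3 Theorem of \cite{BBMS}. If $\Gamma$ is a finitely generated normal subgroup of a finitely presented group $J$, and $J/\Gamma$ is of type $F_3$, then the fiber product $J\times_{J/\Gamma}J\cong\Gamma\rtimes J$ is finitely presented.

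\begin{thm}\label{main}
The hyperelliptic Torelli group $\SI_g$ is finitely presented for every $g\ge13$.
\end{thm}

\begin{proof}
The group $G_b$ contains the braid group $B_{2g}$ with index two, so it is finitely presented. By Proposition~\ref{tame} it acts on $\Phi/R$ for a cofinal family of small subgroups $R$. We only consider these subgroups.

The quotient $G_b/N_b$ is commensurable with an extension of $\Sp_{2g-2}(\Z)$ by a finitely generated nilpotent group, so it is of type $F_\infty$. By the 1-2-3 Theorem, $N_b\rtimes G_b$ is finitely presented. It maps to $N\rtimes G_b$, which is the direct limit of the groups $(\Phi/R)\rtimes G_b$. So the inclusion of $N_b$ has a lift $\varphi_b\colon N_b\to\Phi/R$. This holds for every arc. The stabilizer in $N$ of a $3$-disk fixes an arc, so its inclusion lifts too.

Fix a $3$-disk $\Delta_0$ disjoint from $b$ and a lift $\varphi_{\Delta_0}\colon N_{\Delta_0}\to\Phi/R$. All the groups involved are finitely generated, so after enlarging $R$ we may assume the following:
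\begin{itemize}
\item $\varphi_b$ is $G_b$-equivariant;
\item each $n\in N_b$ acts on $\Phi/R$ as conjugation by $\varphi_b(n)$;
\item $\varphi_{\Delta_0}$ is equivariant under the stabilizer of $\Delta_0$ in $G_b$.
\end{itemize}
The group $G_b$ is transitive on the vertices of $\mathcal L$. Translating $\varphi_{\Delta_0}$ therefore gives a well defined equivariant family of lifts $\varphi_\Delta$. They respect the relations (3) of Proposition~\ref{amalgam}. The identifications (1) and (2) fall into finitely many $G_b$-orbits and concern finitely generated groups. So they are respected after one more enlargement of $R$.

We obtain a section $N\to\Phi/R$ of the projection. Hence $N$ is a retract of a finitely presented group, and so it is finitely presented.
\end{proof}

Let $\BI_n\subset B_n$ be the kernel of the unreduced Burau representation evaluated at $t=-1$.

\begin{cor}\label{burau}
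The group $\BI_n$ is finitely presented for every $n\ge27$.
\end{cor}

\begin{proof}
We have $\BI_{2g+1}\cong\SI_g\times\Z$ by \cite{BM}, which settles the odd case. Let $n=2g$ with $g\ge14$, and identify $B_n$ with the mapping class group of the disk $D$ complementary to an arc $y$. The kernel of its action on $H$ is $\BI_n$ (see \cite[Section 1]{BMP}), so $\BI_n\cong N_y=M(N')$. By Theorem~\ref{main} the group $N'\cong\SI_{g-1}$ is finitely presented. So $N'=Q_r$ for large $r$, and Theorem~\ref{stab} applies.
\end{proof}

Our argument uses compactness and does not produce an explicit presentation. The bound $g\ge13$ comes from Proposition~\ref{vanish}. Since $\SI_2$ and $\SI_3$ are not finitely presented, the following cases remain.

\begin{que}
Is $\SI_g$ finitely presented for $4\le g\le12$?
\end{que}

\end{document}
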